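\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\hv}{hv}

\title{An $O((\log\log W)^2)$ Bound on the Randomized\\ Competitiveness of Weighted Flow Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the online problem of preemptively scheduling jobs on one machine so as to minimize their total weighted flow time. Let $W$, $P$ and $D$ be the ratios between the largest and the smallest weight, size and density. The best known competitive ratio is $O(\log\min\{W,P,D\})$, and it is achieved deterministically (Azar and Touitou, FOCS 2018). For randomized algorithms, Lindermayr recently proved lower bounds of $\Omega(\log\log W)$, $\Omega(\log\log\log P)$ and $\Omega(\log\log\log D)$. We give a randomized algorithm with competitive ratio
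\[O\left(\min\{\log\log W,\ \log\log\log P,\ \log\log\log D\}^2\right),\]
which needs no advance knowledge of the parameters. This determines the randomized competitive ratio up to squaring in each of the three parameters. It also shows that randomization helps, since the bound is exponentially smaller than the deterministic lower bound of Bansal and Chan (SODA 2009).

The algorithm adds one weight class at a time. Its core is a rule for dividing the machine between one class of heavy jobs and all lighter jobs, whose guarantee has separate coefficients for the two kinds of jobs. With a random coefficient for the heavy jobs, each of $K$ well-separated classes adds only $O((\log K)/K)$ to the competitive ratio.
\end{abstract}

\section{Introduction}

The flow time of a job is the time between its arrival and its completion, and total flow time is among the most basic objectives in scheduling. If all jobs are equally important, then processing the job with the shortest remaining processing time (SRPT) is optimal on one machine \cite{Schrage}. Weights make the problem much harder. The offline problem now has a constant-factor approximation \cite{BGK} and an approximation scheme \cite{ARW}, and the online problem has a constant competitive ratio if the algorithm is given a slightly faster machine \cite{BLMP}. Without such help, the known online upper and lower bounds are far apart.

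\textbf{Problem definition (informal):} Jobs arrive over time at a single machine. Each job has a size and a weight, both revealed on arrival, and its density is its weight divided by its size. At any time the algorithm processes one pending job, and it may preempt for free. Its cost is the weighted sum of the flow times, which equals the time integral of the pending weight. We write $n$ for the number of jobs, and $W$, $P$ and $D$ for the ratios of the largest to the smallest weight, size and density.

\textbf{Competitive Analysis:} A randomized algorithm is $c$-competitive if, on every input, its expected cost is at most $c$ times the cost of the best offline schedule. The input is fixed independently of the random choices, that is, the adversary is oblivious. As usual, we place no limit on the computation performed by an online algorithm. Ours solves knapsack-type problems exactly, and we do not claim that it runs in polynomial time.

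\textbf{Background:} Chekuri, Khanna and Zhu \cite{CKZ} gave an $O(\log^2P)$-competitive algorithm which knows $P$. Bansal and Dhamdhere \cite{BD} obtained $O(\log W)$ by rounding the weights to powers of two and keeping the total weights of the resulting classes balanced. Azar and Touitou \cite{AT} obtained $O(\log\min\{W,P,D\})$. All these algorithms are deterministic. Bansal and Chan \cite{BC} proved that every deterministic algorithm has competitive ratio
\[\Omega\left(\min\left\{\sqrt{\log W/\log\log W},\ \sqrt{\log\log P/\log\log\log P}\right\}\right).\]
Very recently, Lindermayr \cite{Lindermayr} proved a lower bound of $\Omega(\min\{\log\log W,\log\log\log\min\{P,D,n\}\})$ for randomized algorithms. Thus, the gap for randomized algorithms is exponential in terms of $W$, and doubly exponential in terms of $P$ and $D$. To our knowledge, no randomized algorithm was known to improve asymptotically on the deterministic ones.

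\textbf{Our contributions:} We show that randomization does help, and that the randomized lower bounds in $W$, $P$ and $D$ are correct up to squaring.
\begin{enumerate}
\item An $O(\log K)$-competitive algorithm when there are $K$ possible weights, any two of which differ by a factor of at least $8K\lceil\log(K+1)\rceil$ (Theorem \ref{thm_sep}).
\item An $O((\log\log W)^2)$-competitive algorithm for arbitrary inputs (Theorem \ref{thm_W}).
\item An algorithm which, in addition, is $O((\log\log\log\min\{P,D\})^2)$-competitive and $O((\log\log n)^2)$-competitive (Theorem \ref{thm_P}).
\end{enumerate}

Our starting point is an idea from the work of Azar, Chiplunkar and Kaplan \cite{ACK} on matching with delays. They compare their algorithm on trees with every solution, using one coefficient for the solution's connection cost and another for its delay cost. The loss from embedding a metric into a tree then multiplies only the first coefficient, which is a constant, and so their two logarithmic losses do not compound.

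We apply this idea to a recursion over weight classes. Suppose we have a $c$-competitive algorithm for some light jobs, and we add a class of heavy jobs of weight $1$. We divide the machine so that the light jobs face an instance whose optimum is, up to a small error, at most $1$ times the light weight plus $y$ times the heavy weight of any solution. The ratio $c$ is thus multiplied by $1$. We also show that the number of heavy jobs we keep is bounded by the rate at which the best such bound changes with $y$. When $y\leq1$ is drawn from a geometric distribution, the savings for small $y$ pay for almost all the heavy jobs kept for larger $y$. The main technical step is an exchange lemma (Lemma \ref{lem_exchange}), which ensures that a single processing order is good for all solutions simultaneously.

We use several other known ideas. The covering constraints in Definition \ref{def_height} are of the kind used offline by Bansal and Pruhs \cite{BP}, and work functions go back to task systems \cite{BLS}. Lemmas \ref{lem_divide} and \ref{lem_balance} abstract the volume argument of \cite{BD}, which was also used in \cite{AT} to combine algorithms. The distribution of $y$ comes from randomized ski rental \cite{KMMO}, and its use resembles following the perturbed leader \cite{KV}. The improvement from $K$ to $\log K$ parallels the one for parking permits \cite{Meyerson}. Section \ref{sec_P} uses the fractional optimality of processing by density (see \cite{BLMP}), and the device of keeping one started job per weight and density class \cite{CKZ}.

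\textbf{Extensions:} We bound the expected pending weight at every fixed time. Hence the same ratios hold when the speed of the machine varies over time, or when the machine is sometimes unavailable, provided that the adversary uses the same machine and fixes its behavior in advance.

\textbf{Organization of the paper:} Section \ref{sec_prelim} introduces the benchmark used throughout. Section \ref{sec_W} proves the bound in terms of $W$, and Section \ref{sec_P} derives the other bounds from it. Section \ref{sec_rem} lists open problems. The proofs of three routine lemmas are in the appendices.

\section{Preliminaries}\label{sec_prelim}

Logarithms are to base two, and inside asymptotic notation they are taken to be at least $1$. An input is a sequence of arrivals, separated by periods in which the machine runs. Simultaneous arrivals are presented one by one, and a \emph{moment} is any point of this process.

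Fix a moment, and number the jobs released so far $1,\ldots,n$ in order of arrival. Job $j$ has size $p_j>0$ and weight $w_j>0$. For a set $X$ of jobs, $p(X)$ is its total original size and $w(X)$ is its total weight. We write $[l,s]$ for the set of jobs $\{l,\ldots,s\}$. All schedules which never idle while a job is pending have the same total remaining size. We call it the \emph{backlog} and denote it by $V$. Let $V_l$ be the backlog just before job $l$ arrived, so that $V_1=0$, and let $V_{n+1}=V$.

\begin{definition}\label{def_height}
The \emph{height} of a set $X\subseteq[1,n]$ is
\[h(X)=\min_{1\leq l\leq n+1}\big(V_l+p(X\cap[l,n])\big).\]
The \emph{work function} $F$, the \emph{capacity} $G$ and the \emph{threshold} $\varphi$ are given by
\[F(v)=\min\{w(X):h(X)\geq v\},\qquad G(b)=\max\{h(X):w(X)\leq b\},\qquad\varphi=F(V).\]
\end{definition}

Informally, $h(X)$ is the amount of backlog that can be stored in the jobs of $X$. The empty set has height $0$ and the set of all jobs has height $V$. Hence $F(v)=0$ for $v\leq0$, $F(v)=\infty$ for $v>V$, and $G(0)=0$. Moreover, $\varphi$ is the least $b$ with $G(b)=V$. A superscript $+$ will denote a value just after an arrival. The following is immediate from the definition.

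\begin{observation}\label{obs_update}
While the machine runs, $h(X)$ is replaced by $\min\{h(X),V\}$. Hence $G(b)$ is replaced by $\min\{G(b),V\}$, and $F(v)$ is unchanged for $v\leq V$. When a job $j$ of size $p$ and weight $w$ arrives, every set $X$ of earlier jobs has $h^+(X)=h(X)$ and $h^+(X\cup\{j\})=h(X)+p$. Hence
\[F^+(v)=\min\{F(v),\,F(v-p)+w\},\qquad G^+(b)\geq G(b),\qquad G^+(b+w)\geq G(b)+p.\]
\end{observation}

\begin{definition}
An algorithm is \emph{locally $c$-competitive} if it never idles while a job is pending, and on every input, at every moment, its expected pending weight is at most $c\varphi$.
\end{definition}

The next two lemmas are proved in Appendix \ref{app_a}.

\begin{lemma}\label{lem_opt}
In any schedule, at any moment, the set of pending jobs has height $V$, and thus weight at least $\varphi$. Consequently, a locally $c$-competitive algorithm is $c$-competitive.
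\end{lemma}

\begin{lemma}\label{lem_srpt}
If all the jobs have the same weight, then SRPT is locally $1$-competitive.
\end{lemma}

\section{The $O((\log\log W)^2)$ Upper bound}\label{sec_W}

In this section we prove the following result.

\begin{theorem}\label{thm_W}
There is a randomized online algorithm for weighted flow time on one machine which is $O((\log\log W)^2)$-competitive and does not know $W$ in advance.
\end{theorem}

We first give a general tool for dividing the machine among groups of jobs. We then apply it to one heavy class and all the lighter jobs, and finally we recurse over the classes.

\subsection{Dividing the Machine}

Suppose that each job is assigned on arrival to a \emph{part}, and that at any time the machine is lent to one part. Each part $r$ then sees an input of its own, consisting of the arrivals of its jobs and the periods in which it holds the machine. Let $V_r$, $G_r$ and $\varphi_r$ be the backlog, the capacity and the threshold of this input. We always lend the machine to a part with positive backlog if there is one, so that $V=\sum_rV_r$. (Subscripts $r$ refer to parts, and subscripts $l$ refer to jobs.)

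The capacity of a part depends only on its input, and not on the algorithm which schedules its jobs. Our decisions on dividing the machine will therefore never depend on the random choices made inside the parts. Conditioned on our own random choices, each part receives a fixed input, and the guarantee of its algorithm applies.

\begin{lemma}\label{lem_divide}
Suppose that, just after an arrival, each $v\in[0,V]$ is given a vector of nonnegative \emph{budgets} $b(v)=(b_r(v))_r$, with $b(0)=0$. Suppose that these vectors take finitely many values, that any two of them are comparable coordinatewise, and that
\begin{equation}\label{eqn_inv}
\sum_rG_r(b_r(v))\geq v\qquad\text{for all }v\in[0,V].
\end{equation}
Then the machine can be divided online so that (\ref{eqn_inv}), with the current value of $V$, holds until the next arrival. In particular, $\varphi_r\leq b_r(V)$ for every $r$ during this time.
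\end{lemma}

\begin{proof}
Keep the given vectors fixed, and repeat the following step while $V>0$. Let $b^*$ be the largest given vector for which some part $r$ has $G_r(b^*_r)<V_r$. It exists because the zero vector has this property. Lend the machine to such a part $r$ until $V_r$ drops to $G_r(b^*_r)$.

Consider a given vector $b$ during this step. If $b\leq b^*$, then $G_r(b_r)\leq G_r(b^*_r)\leq V_r$ throughout, so no term of its sum in (\ref{eqn_inv}) changes. Otherwise $b$ is larger than $b^*$, so each term equals the backlog of its part, and the sum equals $V$ throughout. In both cases (\ref{eqn_inv}) is preserved. Each step creates an equality $G_r(b^*_r)=V_r$ which persists until the next arrival, so there are finitely many steps. Finally, (\ref{eqn_inv}) for $v=V$ forces $G_r(b_r(V))=V_r$ for every $r$.
\end{proof}

To apply the lemma, it remains to check that arrivals preserve (\ref{eqn_inv}). For this purpose we let $b(v)=0$ for $v<0$, where (\ref{eqn_inv}) holds trivially. Here is a first application.

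\begin{lemma}\label{lem_balance}
Suppose that the jobs are assigned to parts by a deterministic online rule, and that part $r$ has a locally $c_r$-competitive algorithm. Then there is a locally $\left(\sum_rc_r\right)$-competitive algorithm for all the jobs, where the sum is over the parts which receive a job.
\end{lemma}

\begin{proof}
Take $b_r(v)=F(v)$ for all $r$. Let a job of size $p$ and weight $w$ arrive, and let $0\leq v\leq V+p$. If $F^+(v)=F(v)$, then (\ref{eqn_inv}) persists at $v$, because capacities do not decrease. Otherwise $F^+(v)=F(v-p)+w$. The additional budget $w$ gains at least $p$ in the part of the new job, so (\ref{eqn_inv}) at $v$ follows from the old inequality at $v-p$. Lemma \ref{lem_divide} gives $\varphi_r\leq\varphi$ for every $r$, at every moment.
\end{proof}

\subsection{A Deterministic Rule for Heavy and Light Jobs}\label{subsec_two}

In this subsection every job is either \emph{heavy}, with weight exactly $1$, or \emph{light}, with weight at most $\mu<1$. Let $\hv(X)$ be the number of heavy jobs in $X$. For $y\geq0$, define
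\[w_y(X)=\sum_{j\in X\text{ light}}w_j+y\cdot\hv(X),\qquad F_y(v)=\min\{w_y(X):h(X)\geq v\}.\]
Thus $F_y$ is the work function of the whole input when heavy jobs are priced at $y$, and $F_1=F$.

For $y'\leq y$, the difference $F_y(v)-F_{y'}(v)$ measures how useful heavy jobs are for storing backlog $v$. We show that it is nondecreasing in $v$, up to the weight of a single light job.

\begin{lemma}\label{lem_exchange}
Let $0\leq y'\leq y$. At any moment, for all $0\leq u\leq v\leq V$,
\[F_y(u)-F_{y'}(u)\leq F_y(v)-F_{y'}(v)+\mu.\]
\end{lemma}

\begin{proof}
Let $A$ attain $F_y(v)$ and let $B$ attain $F_{y'}(u)$. Among all such pairs, take one whose symmetric difference is smallest. We will construct sets $A'$ and $B'$ with the following properties.
\begin{enumerate}
\item[(i)] $h(A')\geq v$ and $h(B')\geq u$.
\item[(ii)] Every job occurs in $A'$ and $B'$ together as often as in $A$ and $B$ together, except for at most one light job, which occurs once more.
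\item[(iii)] $\hv(A')\geq\hv(B)$.
\end{enumerate}
This suffices, because then
\begin{align*}
F_y(u)+F_{y'}(v)&\leq w_y(B')+w_y(A')-(y-y')\hv(A')\\
&\leq w_y(A)+w_y(B)+\mu-(y-y')\hv(B)=F_y(v)+F_{y'}(u)+\mu.
\end{align*}

We first record a consequence of the choice of $A$ and $B$.
\begin{quote}
$(*)$ Given a heavy job of $A\setminus B$ and a heavy job of $B\setminus A$, the later of the two is strictly smaller.
\end{quote}
Otherwise, in the set containing the earlier job, we could replace it by the later one. This would not lower the height or change the price, and it would shrink the symmetric difference.

\medskip\noindent\textbf{Choosing a cut.} For $0\leq s\leq n$, let $A_{>s}=A\cap[s+1,n]$ and $B_{>s}=B\cap[s+1,n]$, and define
\[v_s=v-p(A_{>s}),\qquad u_s=u-p(B_{>s}),\qquad k_s=\hv(A_{>s})-\hv(B_{>s}).\]
Say that $X\subseteq[1,s]$ \emph{meets} the target $z$ if $V_l+p(X\cap[l,s])\geq z$ for all $1\leq l\leq s$. Then $h(X\cup A_{>s})\geq v$ if and only if $X$ meets $v_s$. Likewise, $h(X\cup B_{>s})\geq u$ if and only if $X$ meets $u_s$. Call $s$ \emph{admissible} if one of the following holds.
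\begin{enumerate}
\item[(a)] $v_s\geq u_s$ and $k_s\geq0$.
\item[(b)] $v_s<u_s$, $k_s\geq1$, and every heavy job of $(B\setminus A)\cap[1,s]$ has size greater than $u_s-v_s$.
\end{enumerate}
The index $n$ satisfies (a). Let $s$ be the smallest admissible index. In situation (a), let $X=A\cap[1,s]$ and $Y=B\cap[1,s]$. In situation (b), let $X=B\cap[1,s]$ and $Y=A\cap[1,s]$. With $z=\min\{u_s,v_s\}$ and $x=|u_s-v_s|$, the set $X$ meets $z+x$ and the set $Y$ meets $z$.

We now exchange the targets: we modify $X$ into a set $X'$ which meets $z$, and $Y$ into a set $Y'$ which meets $z+x$.

\medskip\noindent\textbf{Case 1: $p(X\setminus Y)\leq x$.} Let $R=X\setminus Y$, $X'=X\setminus R$ and $Y'=Y\cup R$. Then $X'$ meets $z$ because it loses size at most $x$, and $Y'$ meets $z+x$ because it contains $X$.

\medskip In the remaining cases, let $i$ be the largest index for which $R=(X\setminus Y)\cap[i,s]$ has $p(R)>x$. Then $i\in R$ and $p(R\setminus\{i\})\leq x$.

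\medskip\noindent\textbf{Case 2: $i$ is light.} Let $X'=X\setminus(R\setminus\{i\})$ and $Y'=Y\cup R$. Again $X'$ loses at most $x$. For $l\leq i$, the set $Y'$ gains more than $x$ within $[l,s]$, and for $l>i$ it contains $X\cap[l,s]$. So both sets meet their targets. Only the light job $i$ is duplicated.

\medskip\noindent\textbf{Case 3: $i$ is heavy.} Let $Z=(Y\setminus X)\cap[i+1,s]$.

We claim that all the jobs of $Z$ are light. Suppose that $j\in Z$ is heavy. By $(*)$, $p_j<p_i$. Replace $j$ by $i$ in $Y$. The size within $[l,s]$ does not decrease if $l\leq i$ or $l>j$. If $i<l\leq j$, then the new set contains $X\cap Y$, and
\[V_l+p(X\cap Y\cap[l,s])\geq V_l+p(X\cap[l,s])-p(R\setminus\{i\})\geq z.\]
So the new set meets $z$. The same replacement in $A$ or $B$ therefore keeps that set optimal and shrinks the symmetric difference, a contradiction.

Next, let $e=p(R)-x$, so that $0<e\leq p_i$. We claim that $p(Z)\geq e$. Otherwise, on passing from $s$ to $i-1$, the target of $X$ minus the target of $Y$ becomes $x-p(R)+p(Z)\in[-p_i,0)$. In situation (a), this means $0<u_{i-1}-v_{i-1}\leq p_i$. Moreover, $k_{i-1}\geq k_s+1$ because $Z$ is light, and by $(*)$ the heavy jobs of $B\setminus A$ before $i$ are larger than $p_i$. So $i-1$ satisfies (b). In situation (b), it means $v_{i-1}>u_{i-1}$. Moreover, $i$ is the only heavy job of $R$, since such jobs have size greater than $x$. So $k_{i-1}\geq k_s-1\geq0$, and $i-1$ satisfies (a). Either conclusion contradicts the choice of $s$.

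Let $T\subseteq Z$ be an inclusion-minimal set with $p(T)\geq e$, fix $j\in T$, and let
\[X'=(X\setminus R)\cup T,\qquad Y'=(Y\cup R)\setminus(T\setminus\{j\}).\]
For $l\leq i$, within $[l,s]$, the set $X'$ loses $p(R)-p(T)\leq x$ and the set $Y'$ gains $p(R)-p(T\setminus\{j\})>x$. For $l>i$, the set $X'$ loses at most $p(R\setminus\{i\})\leq x$, and $Y'$ contains $X\cap[l,s]$. So both sets meet their targets. Only the light job $j$ is duplicated.

\medskip\noindent\textbf{Assembling the sets.} In situation (a), let $A'=Y'\cup A_{>s}$ and $B'=X'\cup B_{>s}$. In situation (b), let $A'=X'\cup A_{>s}$ and $B'=Y'\cup B_{>s}$. Properties (i) and (ii) follow from the above. In situation (a), $Y'$ contains every heavy job of $B\cap[1,s]$, so $\hv(A')\geq\hv(B)+k_s$. In situation (b), $R$ contains at most one heavy job, so $X'$ misses at most one heavy job of $B\cap[1,s]$, and $\hv(A')\geq\hv(B)+k_s-1$. In both situations (iii) follows.
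\end{proof}

We now let the light jobs form a part $L$ and the heavy jobs form a part $H$. The bound on $\varphi_L$ below is the two-coefficient guarantee: $F_y(V)$ is at most the pending light weight, plus $y$ times the pending heavy weight, of every schedule.

\begin{lemma}\label{lem_two}
Let $\eta,c>0$ satisfy $\mu\leq\eta/c$, and let $0<\delta\leq y$. Define
\[\psi(v)=(1+\eta)F_y(v)-F_{y-\delta}(v).\]
The machine can be divided between $L$ and $H$, deterministically and online, so that at every moment
\[\varphi_L\leq F_y(V)+\frac{\psi(V)}{c\delta}\qquad\text{and}\qquad\varphi_H\leq\frac{\psi(V)}{\delta}.\]
\end{lemma}

\begin{proof}
Note that $\psi\geq0$. We apply Lemma \ref{lem_divide} with the budgets
\[b_H(v)=\lfloor\psi(v)/\delta\rfloor,\qquad b_L(v)=F_y(v)+b_H(v)/c.\]
They take finitely many values, vanish for $v\leq0$, and do not change for $v\leq V$ while the machine runs.

We first check that any two budget vectors are comparable. This is clear if their coordinates $b_H$ are equal. So suppose that $b_H(u)\geq b_H(v)+1$. It suffices to show $F_y(v)\leq F_y(u)+1/c$, since this gives $b_L(u)\geq b_L(v)$. If $u\geq v$, this holds by the monotonicity of $F_y$. If $u<v$, then Lemma \ref{lem_exchange} gives
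\[0<\psi(u)-\psi(v)\leq\mu-\eta\,\big(F_y(v)-F_y(u)\big),\]
and hence $F_y(v)-F_y(u)<\mu/\eta\leq1/c$.

Next, we check that an arrival preserves (\ref{eqn_inv}). Let the new job have size $p$, and let $0\leq v\leq V+p$. The recurrence of Observation \ref{obs_update}, applied to $F_y$, leaves three possibilities.
\begin{itemize}
\item $F_y^+(v)=F_y(v)$. Since $F^+_{y-\delta}(v)\leq F_{y-\delta}(v)$, we have $\psi^+(v)\geq\psi(v)$. So neither budget at $v$ decreases, and neither do the capacities.
\item The job is light, with weight $w$, and $F_y^+(v)=F_y(v-p)+w$. Since $F^+_{y-\delta}(v)\leq F_{y-\delta}(v-p)+w$, we have $\psi^+(v)\geq\psi(v-p)$. So $b_H^+(v)\geq b_H(v-p)$ and $b_L^+(v)\geq b_L(v-p)+w$.
\item The job is heavy and $F_y^+(v)=F_y(v-p)+y$. Since $F^+_{y-\delta}(v)\leq F_{y-\delta}(v-p)+y-\delta$, we have $\psi^+(v)\geq\psi(v-p)+\delta$. So $b_H^+(v)\geq b_H(v-p)+1$ and $b_L^+(v)\geq b_L(v-p)$.
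\end{itemize}
In the last two cases, the budget of the part receiving the job exceeds its old budget at $v-p$ by at least the weight of the job. This gains at least $p$, so (\ref{eqn_inv}) at $v$ follows from the old inequality at $v-p$. Lemma \ref{lem_divide} now gives $\varphi_L\leq b_L(V)$ and $\varphi_H\leq b_H(V)$.
\end{proof}

\subsection{The Randomized Algorithm}

We now choose the price $y$ at random.

\begin{lemma}\label{lem_step}
Let $m\geq1$ be an integer, let $c\geq4m$, and let $0<\eta\leq1$. Suppose that every job is either heavy, with weight $1$, or light, with weight at most $\eta/c$. If there is a locally $c$-competitive algorithm for the light jobs, then there is a locally $c'$-competitive algorithm for all the jobs, where
\[c'=c+2m\left(\eta+\frac{1}{2^m-1}\right).\]
\end{lemma}

\begin{proof}
Draw $i\in\{1,\ldots,m\}$ once, at the start, with probability $\pi_i=2^{i-1}/(2^m-1)$. Divide the machine by Lemma \ref{lem_two} with $y=i/m$ and $\delta=1/m$. Run the given algorithm in $L$, with independent randomness, and run SRPT in $H$.

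Fix a moment. Let $f_j=F_{j/m}(V)$ for $0\leq j\leq m$, and let $d_j=f_j-f_{j-1}$ for $j\geq1$. These numbers do not depend on any random choice, and $0\leq f_0\leq\cdots\leq f_m=\varphi$. By Lemmas \ref{lem_srpt} and \ref{lem_two}, the expected pending weight, conditioned on $i$, is at most
\[c\varphi_L+\varphi_H\leq cf_i+2m\,\psi(V)\leq cf_i+2m\,d_i+2m\eta\,\varphi.\]
Since $f_i=\varphi-\sum_{j>i}d_j$, and $\sum_{i<j}\pi_i\geq\pi_j/2$ for $j\geq2$, we have
\[c\sum_{i=1}^m\pi_if_i=c\varphi-c\sum_{j=2}^md_j\sum_{i<j}\pi_i\leq c\varphi-2m\sum_{j=2}^m\pi_jd_j.\]
The subtracted sum cancels every term of $2m\sum_i\pi_id_i$ except the first. Hence the expected pending weight is at most $c\varphi+2m\pi_1d_1+2m\eta\varphi\leq c'\varphi$.
\end{proof}

\begin{theorem}\label{thm_sep}
Let $m=\lceil\log(K+1)\rceil$. Suppose that all weights belong to a known set of at most $K$ values, any two of which differ by a factor of at least $8mK$. Then there is a locally $8m$-competitive algorithm.
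\end{theorem}

\begin{proof}
Let $c_k=4m+4mk/K$. We show by induction on $k$ that the jobs with the $k$ smallest values have a locally $c_k$-competitive algorithm. For $k=0$ there are no jobs. For the inductive step, scale the $k^{\text{th}}$ value to $1$ and let $\eta=1/K$. The smaller values are at most $1/(8mK)\leq\eta/c_{k-1}$. Since $2^m-1\geq K$, Lemma \ref{lem_step} increases the ratio by at most $4m/K$.
\end{proof}

\begin{lemma}\label{lem_K}
If all weights belong to a known set of $K$ consecutive powers of two, then there is a locally $O(\log^2K)$-competitive algorithm.
\end{lemma}

\begin{proof}
Let $m$ be as in Theorem \ref{thm_sep} and let $g=\lceil\log(8mK)\rceil$. Assign a job of weight $2^k$ to part $k\bmod g$. Theorem \ref{thm_sep} applies to each part, so Lemma \ref{lem_balance} gives the ratio $8mg$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_W}]
Round every weight up to a power of two, which loses a factor of at most $2$. Let $2^{k_0}$ be the rounded weight of the first job. For $i\geq0$, let $K_i=2^{2^i}$, and let $\mathcal{A}_i$ be the algorithm of Lemma \ref{lem_K} for the weights $2^k$ with $|k-k_0|\leq K_i$. It is locally $O(4^i)$-competitive. Assign each job to the first $\mathcal{A}_i$ which accepts its weight, and combine these algorithms by Lemma \ref{lem_balance}.

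Let $i^*$ be the least index with $K_{i^*}\geq\lceil\log W\rceil$. Only $\mathcal{A}_0,\ldots,\mathcal{A}_{i^*}$ receive jobs, and $2^{i^*}=O(\log\log W)$. The ratios of these algorithms sum to $O(4^{i^*})$, and Lemma \ref{lem_opt} completes the proof.
\end{proof}

\section{The $O((\log\log\log P)^2)$ Upper bound}\label{sec_P}

We now remove the dependence on $W$.

\begin{theorem}\label{thm_P}
There is a randomized online algorithm for weighted flow time on one machine, which knows none of the parameters in advance, with competitive ratio
\[O\left(\min\{\log\log W,\ \log\log\log P,\ \log\log\log D,\ \log\log n\}^2\right).\]
\end{theorem}

We continue to assume that the weights are powers of two. Let $s_j=2^{\lceil\log p_j\rceil}$, and call $(w_j,s_j)$ the \emph{type} of job $j$. Until the end of the proof of Lemma \ref{lem_N}, we assume a known integer $N\geq1$ such that at most $N$ types occur with any one weight.

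We group the weights into blocks of $O(\log N)$ consecutive powers of two, and use Lemma \ref{lem_K} in each block. A job which its block does not need is sent to a common \emph{pool}, which is scheduled fractionally. We will see that the thresholds of the blocks then sum to $O(\varphi)$.

\subsection{The Pool}\label{subsec_pool}

A pending job $j$ in the pool has \emph{rate} $s_j/w_j$ and \emph{offset} $Nw_j$. Its \emph{length} is its remaining size divided by its rate. Thus, the length of an unstarted job lies in $(w_j/2,w_j]$.

A \emph{layout} gives the jobs disjoint finite unions of intervals of the half-line $[0,\infty)$. The set given to a job must lie to the right of its offset and have measure at most its length. The \emph{volume} of a layout in $[0,b]$ is the sum, over the jobs, of the rate times the measure received in $[0,b]$. Let $G_\circ(b)$ be the largest volume of a layout in $[0,b]$, let $V_\circ$ be the backlog of the pool, and let $\varphi_\circ$ be the least $b$ with $G_\circ(b)=V_\circ$.

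The \emph{greedy layout} sweeps from left to right. Among the jobs whose offset has been reached and whose length is not yet exhausted, it selects one of highest rate, breaking ties in favor of the latest arrival. Whenever the pool holds the machine, it processes the job at the right end of the greedy layout. The following lemma is proved in Appendix \ref{app_b}.

\begin{lemma}\label{lem_pool}
The pool has the following properties.
\begin{enumerate}
\item $G_\circ$ is nondecreasing and $G_\circ(0)=0$. While the pool runs, $G_\circ(b)$ is replaced by $\min\{G_\circ(b),V_\circ\}$.
\item When a job of size $p$ and weight $w$ joins the pool, $G_\circ$ does not decrease, and $G_\circ^+(b+w)\geq G_\circ(b)+p$ for all $b\geq Nw$.
\item The pending weight in the pool is at most $4\varphi_\circ$.
\end{enumerate}
\end{lemma}

The proof of Lemma \ref{lem_divide} used only the properties of capacities listed in item 1. Hence the pool can serve as a part in that lemma, with $G_\circ$ as its capacity.

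\subsection{The Blocks}

Let $K=\lceil\log(4N(N+1))\rceil$. For each integer $r$, \emph{block} $r$ is a part responsible for the weights $2^k$ with $rK\leq k<(r+1)K$, and it runs the algorithm of Lemma \ref{lem_K}. When a job of size $p$ and weight $w$ arrives, let $r$ be the block responsible for $w$. If
\begin{equation}\label{eqn_gate}
G_r(b+2w)\geq G_r(b)+p\qquad\text{for all }b\in[0,2Nw],
\end{equation}
then the job is sent to the pool. Otherwise it joins block $r$.

\begin{lemma}\label{lem_block}
At every moment, $\varphi_r\leq2^{(r+2)K}$ for every block $r$.
\end{lemma}

\begin{proof}
In this proof, indices, backlogs and heights refer to the input of block $r$. Let $A$ be a set which attains the threshold of the block. We show that $A$ has at most $4N+4$ jobs of each type. This implies $\varphi_r\leq N(4N+4)2^{(r+1)K}\leq2^{(r+2)K}$.

Suppose that $A$ contains jobs $j_1<\cdots<j_{4N+5}$ of the same type, with weight $w$, and let $j=j_{4N+5}$. Consider the moment just before $j$ arrived, and let $b\leq2Nw$. Let $B$ be a set of weight at most $b$ and of height $G_r(b)$ at that moment. It has at most $2N$ jobs of weight $w$. Hence two of the jobs $j_{2N+3},\ldots,j_{4N+4}$, say $i<i'$, are not in $B$. Let $B'=B\cup\{i,i'\}$, and let $l$ attain the minimum in the definition of $h(B')$ at that moment.

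Suppose that $l>i$. The choice of $l$ gives $V_{l'}+p(B'\cap[l',l-1])\geq V_l$ for every $l'\leq l$. Therefore, replacing $A\cap[1,l-1]$ by $B'\cap[1,l-1]$ does not lower the present height of $A$. But the former set has weight at least $(2N+3)w$, and the latter has weight at most $(2N+2)w$. This contradicts the optimality of $A$.

Thus $l\leq i$. Since $i$, $i'$ and $j$ have the same type, $h(B')\geq h(B)+p_i+p_{i'}\geq G_r(b)+p_j$ at that moment. As $B'$ has weight at most $b+2w$, condition (\ref{eqn_gate}) held for $j$. So $j$ was sent to the pool, a contradiction.
\end{proof}

\begin{lemma}\label{lem_N}
Given $N$, there is a locally $O((\log\log N)^2)$-competitive algorithm.
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem_divide} with budget $2F(v)$ for every block and budget $F(v)$ for the pool. Let a job of size $p$ and weight $w$ arrive. As in Lemma \ref{lem_balance}, we need only consider $v$ with $F^+(v)=F(v-p)+w$, and show that the additional budgets gain at least $p$. If the job joins its block, then the block gains $p$ by Observation \ref{obs_update}. If it joins the pool and $F(v-p)\geq Nw$, then the pool gains $p$ by Lemma \ref{lem_pool}. If it joins the pool and $F(v-p)<Nw$, then its block gains $p$ by (\ref{eqn_gate}). Hence, at every moment, $\varphi_\circ\leq\varphi$, and $\varphi_r\leq2\varphi$ for every block $r$.

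If $\varphi=0$, no job is pending. Otherwise, let $r^*$ be the largest integer with $2^{r^*K}\leq2\varphi$. A nonzero threshold $\varphi_r$ is at least $2^{rK}$, so the blocks above $r^*$ have threshold zero. Blocks $r^*$ and $r^*-1$ have threshold at most $2\varphi$ each. By Lemma \ref{lem_block}, the thresholds of all lower blocks sum to at most $2\cdot2^{r^*K}\leq4\varphi$. By Lemmas \ref{lem_K} and \ref{lem_pool}, the expected pending weight is at most $O(\log^2K)\cdot8\varphi+4\varphi$. Finally, $K=O(\log N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_P}]
Round the weights, and define $K_i$ and $\mathcal{A}_i$, as in the proof of Theorem \ref{thm_W}. Let $\mathcal{B}_i$ be the algorithm of Lemma \ref{lem_N} with $N=2^{K_i}$. Both $\mathcal{A}_i$ and $\mathcal{B}_i$ are locally $O(4^i)$-competitive on inputs satisfying their assumptions. Assign each job to the first algorithm in the list $\mathcal{A}_0,\mathcal{B}_0,\mathcal{A}_1,\mathcal{B}_1,\ldots$ whose assumption holds for all jobs released so far, including this one. Combine the algorithms by Lemma \ref{lem_balance}.

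The sizes of two jobs with the same rounded weight differ by a factor of at most $\min\{P,2D\}$. So the number of types with any one weight is at most $N^*=\min\{n,\log P+2,\log D+3\}$. No job is assigned beyond the least index $i^*$ with $K_{i^*}\geq\min\{\lceil\log W\rceil,\log N^*\}$. The competitive ratio is therefore $O(4^{i^*})=O(\min\{\log\log W,\log\log N^*\}^2)$.
\end{proof}

\section{Concluding Remarks and Open Problems}\label{sec_rem}

Together with the lower bounds of \cite{Lindermayr}, our results show that the randomized competitive ratio of weighted flow time is $(\log\log W)^{\Theta(1)}$ as a function of $W$, and $(\log\log\log P)^{\Theta(1)}$ as a function of $P$, and similarly for $D$. The exponent lies between $1$ and $2$ in each case. Several questions remain.
\begin{enumerate}
\item We have not determined the exponent. The second logarithmic factor arises only in Lemma \ref{lem_K}, where the weights are split into well-separated groups so that the error in Lemma \ref{lem_exchange} is negligible. Can this splitting be avoided?
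\item As a function of $n$ alone, there is still an exponential gap between our $O((\log\log n)^2)$ and the lower bound of $\Omega(\log\log\log n)$.
\item Can the same ratios be achieved in polynomial time? Our analysis uses exact work functions, both in the arrival step of Lemma \ref{lem_two} and in Lemma \ref{lem_exchange}.
\end{enumerate}

\appendix
\section{Appendix: Proofs missing from Section \ref{sec_prelim}}\label{app_a}

\begin{proof}[Proof of Lemma \ref{lem_opt}]
Let $X$ be the pending set of the schedule. We may assume $V>0$. Fix $l\leq n$, and let $l'$ be the largest index in $[l,n]$ such that $l'=l$ or $V_{l'}=0$. Let $t$ be the time for which the machine has run since $l'$ arrived. The backlog has been positive throughout this time, so $V=V_{l'}+p([l',n])-t$. The schedule completed all jobs of $[l',n]\setminus X$ within this time. Hence
\[V\leq V_{l'}+p(X\cap[l',n])\leq V_l+p(X\cap[l,n]).\]
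Thus $h(X)=V$. Integrating the pending weight over time gives the last claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_srpt}]
Scale the weights to $1$. Let $Q(k)$ be the sum of the $k$ largest remaining sizes under SRPT, or of all of them if there are fewer. When a job of size $p$ arrives, $Q^+(k)=\max\{Q(k),Q(k-1)+p\}$ for $k\geq1$. While the machine runs, $Q(k)$ is replaced by $\min\{Q(k),V\}$, because SRPT processes a smallest job. By Observation \ref{obs_update}, $G(k)$ obeys the same rules, and both functions start at zero. So $Q(\varphi)=G(\varphi)=V$, which means that at most $\varphi$ jobs are pending.
\end{proof}

\section{Appendix: Proofs missing from Section \ref{subsec_pool}}\label{app_b}

\begin{proof}[Proof of Lemma \ref{lem_pool}]
We first show that the greedy layout attains $G_\circ(b)$ for every $b>0$. Fix $\theta>0$, and call a job \emph{fast} if its rate is at least $\theta$. Let $z$ be the supremum of the points of $[0,b]$ which the greedy layout does not give to a fast job. The fast jobs with offset less than $z$ are laid out completely before $z$. In any layout, the other fast jobs receive at most $b-z$ of $[0,b]$. So no layout gives the fast jobs more of $[0,b]$ than the greedy one does. The volume in $[0,b]$ is the integral of this measure over $\theta$, and the claim follows. In particular, $\varphi_\circ$ is the right end of the greedy layout.

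Processing the job at the right end cuts the greedy layout from the right and leaves the rest of the sweep unchanged. This proves item 1.

For item 2, every old layout remains valid. If $b\geq Nw$, we may restrict the greedy layout to $[0,b]$ and place the new job, whose length is at most $w$, immediately after $b$.

For item 3, the lengths of the pending jobs sum to at most $\varphi_\circ$, so the unstarted jobs have total weight at most $2\varphi_\circ$. Jobs of the same type have the same rate and offset, so the earliest of them is laid out after the others. Hence only the earliest pending job of a type is ever processed, and there are at most $N$ started jobs of each weight. A job of weight $2^k$ is pending only if its offset $N2^k$ is less than $\varphi_\circ$. Summing over $k$, the started jobs also have total weight at most $2\varphi_\circ$.
\end{proof}

\end{document}
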